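\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=30mm,right=30mm,bottom=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\kk}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ul}{\mathrm{ul}}
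\newcommand{\SL}{\mathrm{SL}_2(\C)}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Uniqueness for the mKdV and the cubic NLS]
{Transfer matrix approach to uniqueness for the modified KdV and cubic NLS
equations in the full subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a distributional solution of the real modified KdV equation
(mKdV) or of the one-dimensional cubic nonlinear Schr\"odinger equation (NLS),
focusing or defocusing, is determined by its initial data if it stays bounded
in a uniformly local Sobolev space $H^s_{\ul}(\R)$ with $s>-\frac12$. No decay
is assumed, and the only space-time condition is the local integrability of
the cube of the solution. It follows that the mKdV has exactly one
distributional solution in $L^\infty_tH^s(\R)$ for every datum in $H^s(\R)$,
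$s>-\frac12$, and that it is unconditionally globally well-posed in $H^s$ for
$s\ge\frac16$, both on the line and on the circle. The previous ranges were
$s>\frac14$ and $s\ge\frac13$, respectively. The proof compares the
fundamental matrices of the Lax pairs of two solutions as entire functions of
the spectral parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper is about uniqueness in the Cauchy problems for the cubic nonlinear
Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\dt u+\dx^2u=2\mu|u|^2u,\qquad u|_{t=0}=u_0,
\end{equation}
and the modified KdV equation (mKdV)
\begin{equation}\label{mKdV}
\dt u+\dx^3u=2\mu\,\dx(u^3),\qquad u|_{t=0}=u_0.
\end{equation}
Here $x\in\R$, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). Solutions of
\eqref{mKdV} are always real. Both equations are time reversible, so we work on
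an interval $[0,T]$. We use the usual notion of solution, in which the cube of
$u$ is an ordinary locally integrable function.

\begin{definition}\label{DEF:sol}
A \emph{distributional solution} of \eqref{NLS} or \eqref{mKdV} is a function
$u\in C([0,T];\D'(\R))$ with $u(0)=u_0$, which lies in $L^3([0,T]\times K)$ for
every compact $K\subset\R$ and satisfies the equation in
$\D'((0,T)\times\R)$.
\end{definition}

Continuity in $\D'(\R)$ is no restriction, since it follows from the equation
after a change on a null set of times. The $L^3$ condition holds for all
$u\in C([0,T];H^s)$ precisely when $s\ge\frac16$. Following Kato \cite{Kato}, a
well-posed problem is called \emph{unconditionally} well-posed in $H^s$ when
its solutions are unique in all of $C([0,T];H^s)$.

We first recall what is known. Tsutsumi \cite{Tsu} solved \eqref{NLS} in
$L^2(\R)$, and Kenig-Ponce-Vega \cite{KPV} solved \eqref{mKdV} locally in
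$H^{1/4}(\R)$, in both cases with uniqueness in an auxiliary space. Using
complete integrability, Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HKV}
showed that both flows extend from Schwartz data to continuous maps
\begin{equation}\label{Phi}
\Phi:\R\times H^s(\R)\longrightarrow H^s(\R),\qquad s>-\tfrac12 .
\end{equation}
This is the whole scaling-subcritical range. It singles out the limit of smooth
solutions, but does not exclude other solutions with the same data.

The cubic NLS is unconditionally well-posed for $s\ge\frac16$, by Kato
\cite{Kato} on $\R$ and by Guo-Kwon-Oh \cite{GKO} on $\T=\R/\Z$. For the mKdV,
Molinet-Pilod-Vento obtained the ranges $s>\frac13$ on $\R$ \cite{MPV1} and
$s\ge\frac13$ on $\T$ \cite{MPV2}. Kwon-Oh-Yoon \cite{KOY} reached
$s>\frac14$ on $\R$ by infinitely many normal form reductions. Very recently,
Ouyang \cite{Ou} proved uniqueness for the defocusing mKdV in
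$C([0,T];L^2(\R))$ within the class of Green solutions \cite{KMV,FKV}. These are
defined by evolution identities for the diagonal Green's function of the Lax
operator, in place of the equation itself.

Our first result gives uniqueness of distributional solutions, for both signs,
in the whole range \eqref{Phi}.

\begin{theorem}\label{THM:mKdV}
Let $s>-\frac12$, $T>0$, and let $u_0\in H^s(\R)$ be real. Then the mKdV
\eqref{mKdV} has exactly one distributional solution in
$L^\infty([0,T];H^s(\R))$, namely $u(t)=\Phi(t,u_0)$. In particular, the mKdV is
unconditionally globally well-posed in $H^s(\R)$ for every $s\ge\frac16$.
\end{theorem}

\begin{theorem}\label{THM:NLS}
Let $s>-\frac12$, $T>0$, and $u_0\in H^s(\R)$. Then every distributional
solution of the cubic NLS \eqref{NLS} in $L^\infty([0,T];H^s(\R))$ equals
$\Phi(t,u_0)$. If $s\ge-\frac16$, there is exactly one such solution.
\end{theorem}

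The existence statements come from \cite{HKV}; the uniqueness is new. It does
not depend on spatial decay. Fix $\eta\in C_c^\infty((-2,2))$ with
$0\le\eta\le1$ and $\eta=1$ on $[-1,1]$, and define the uniformly local Sobolev
space by
\[
\|f\|_{H^s_{\ul}}=\sup_{y\in\R}\|\eta(\cdot-y)f\|_{H^s(\R)}.
\]
For $s\le0$, this space contains $H^s(\R)$, $H^s(\T)$, and $L^\infty(\R)$.

\begin{theorem}\label{THM:ul}
Let $s>-\frac12$. Two distributional solutions of \eqref{NLS}, or of
\eqref{mKdV}, which belong to $L^\infty([0,T];H^s_{\ul}(\R))$ and have the same
initial data are equal.
\end{theorem}

For example, merely bounded solutions of either equation are unique. The
corresponding fact for the KdV equation is due to Chapouto-Killip-Vi\c{s}an
\cite{CKV}. On the circle, we obtain the following.

\begin{theorem}\label{THM:T}
\textup{(i)} The mKdV \eqref{mKdV} is unconditionally globally well-posed in
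$H^s(\T)$ for every $s\ge\frac16$.

\noindent
\textup{(ii)} Let $\mu=-1$. Every spatially periodic distributional solution of
\eqref{NLS} or \eqref{mKdV} belongs to $L^\infty([0,T];L^2(\T))$. Hence such
solutions are determined by their initial data, with no Sobolev hypothesis.
\end{theorem}

Part (i) proves the case $k=3$ of the conjecture of Gismondi-Ma-Pathak-Radu
\cite{GMPR} that the KdV equation with nonlinearity $\dx(u^k)$ is
unconditionally well-posed in $H^s(\T)$ for $s\ge\frac12-\frac1k$. It is optimal
in the following sense. The same authors construct nonzero solutions of the
periodic mKdV with zero data in $\bigcap_{s<1/6}C([0,1];H^s(\T))$, where the
cube is defined through a Fourier series and is not an integrable function. See
\cite{Peng} for non-uniqueness of singular solutions of the periodic NLS.

\subsection{Transfer matrix approach}

Below $H^{1/4}(\R)$ for the mKdV and below $L^2(\R)$ for the cubic NLS, the
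solution map is not uniformly continuous on bounded sets (see the discussion in
\cite{HKV}). A Lipschitz bound on the difference of two solutions, as in
\cite{KOY}, is therefore not available. We use instead that each equation is the
compatibility condition of a linear system \cite{ZS,AKNS}
\[
\dx\Psi=A(\kk)\Psi,\qquad \dt\Psi=B(\kk)\Psi,\qquad \Psi|_{(t,x)=(0,0)}=I,
\]
whose coefficients are polynomials in $\kk\in\C$. Given two solutions $u$ and
$\wt u$ with the same data, we show that the entire function
$M=\Psi\wt\Psi^{-1}$ of $\kk$ is constant. There are three difficulties.

\begin{enumerate}
\item The matrix $B$ contains derivatives of $u$, so that $\Psi$ is not a priori
defined. We construct it by approximation. The squares of its entries satisfy
linear equations in divergence form whose coefficients are only quadratic in
$u$, and this gives compactness. For the mKdV, the derivative in the
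nonlinearity is removed by a commutation; see \eqref{corr}.

\item To estimate $\Psi$ for large $\kk$, we need to know that solutions of
$\dx\psi=A\psi$ which decay at one end of the line keep doing so at later
times. However, Definition~\ref{DEF:sol} gives no control of space-time norms as
$|x|\to\infty$. We prove that the local $L^2_{t,x}$-norm automatically grows at
most polynomially, and that this suffices.

\item The resulting estimate only says that $M$ has exponential type zero. We
conclude by a rigidity lemma, which plays the role of Liouville's theorem.
\end{enumerate}

\subsection{Remarks \& comments}

Several ingredients have a history. Applying the Phragm\'en-Lindel\"of principle
to combinations of solutions of two spectral problems is classical in inverse
spectral theory; see for instance Bennewitz \cite{Ben}. The evolution of Weyl
functions has been used to prove uniqueness of classical solutions of integrable
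equations by Sakhnovich \cite{Sak} and Luki\'c-Young \cite{LY}, among others.
The equations for squared eigenfunctions are classical too, and identities of
the same kind define Green solutions \cite{KMV,FKV}. The passage from a
distributional solution to identities for spectral quantities appears in
\cite{CKV}. Coercive currents of microscopic conservation laws were used to
prove local smoothing in \cite{BK,HKV}, and Ouyang \cite{Ou} showed that local
smoothing is automatic for Green solutions. Lemma~\ref{LEM:growth} below is in
this spirit.

Unlike the methods of \cite{MPV1,KOY}, ours depends on integrability, and it
gives no quantitative stability estimate. We make no claim in $H^s$ for
$s\le-\frac12$. At $s=-\frac12$, well-posedness already fails for the cubic NLS
and the focusing mKdV \cite[Appendix A]{HKV}.

\medskip

Section~\ref{SEC:2} treats the equation $\dx\psi=A\psi$ at a fixed time.
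Section~\ref{SEC:3} constructs $\Psi$ for rough solutions. The theorems are
proved in Section~\ref{SEC:4}.

\medskip
\noindent
{\bf Notations.}
We write $|\cdot|$ for the Euclidean norm on $\C^2$ and for the operator norm,
$\jb{\kk}=(1+|\kk|^2)^{1/2}$, and
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
We fix an even function $0\le\chi\in C_c^\infty((-1,1))$ of integral $1$ and put
$\chi_\dl=\dl^{-1}\chi(\cdot/\dl)$. For functions of $(t,x)$, the space
$L^p_{\loc}$ refers to the sets $[0,T]\times K$ with $K$ compact. An entire
function has \emph{exponential type zero} if it is $O(e^{\eps|\kk|})$ for every
$\eps>0$. All rays start at the origin.

\section{Transfer matrices and Weyl solutions}\label{SEC:2}

From here until Subsection~\ref{SUBSEC:proofs}, we fix $-\frac12<s<0$ and $R>0$,
and set
\[
\gamma=s+\tfrac12>0,\qquad \B=\{q:\|q\|_{H^s_{\ul}}\le R\}.
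\]
All constants may depend on $s$ and $R$. The ball $\B$ is stable under
convolution with $\chi_\dl$ and under limits in $\D'$. Given $q$, put
$r=\mu\bar q$ and consider
\begin{equation}\label{ZS}
\dx\psi=A\psi,\qquad A=\kk\sigma_3+Q,\qquad
Q=\begin{pmatrix}0&q\\r&0\end{pmatrix}.
\end{equation}

\subsection{Transfer matrices for rough potentials}

For $q\in L^1_{\loc}(\R)$, the transfer matrix $Y(x,y;\kk)$ is the solution of
$\dx Y=AY$ with $Y(y,y)=I$. It takes values in $\SL$, is continuous, is entire
in $\kk$, and satisfies $Y(x,y)Y(y,z)=Y(x,z)$.

\begin{lemma}\label{LEM:Y}
The transfer matrix extends to all $q\in\B$, with the properties just listed, in
such a way that the following hold.
\begin{itemize}
\item[(i)] For every $a>0$, we have
\begin{equation}\label{Y1}
\big|Y(x,y;\kk)-e^{\kk(x-y)\sigma_3}\big|\le C_a|x-y|^\gamma
\qquad\text{if }\jb{\kk}|x-y|\le a.
\end{equation}
\item[(ii)] If $q_n\in\B$ and $q_n\to q$ in $\D'$, then $Y_n\to Y$ locally
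uniformly in $(x,y,\kk)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $-\frac12<s'<s$. Since $s'+1>\frac12>|s'|$, multiplication is bounded from
$H^{s'}\times H^{s'+1}$ to $H^{s'}$, and $f\mapsto\eta(x)\int_0^xf$ is bounded
from $H^{s'}$ to $H^{s'+1}\subset L^\infty$. Hence, for matrices $F$ in a small
ball of $H^{s'}$, the equation
\[
G=\eta\cdot\Big(I+\int_0^xFG\Big)
\]
has a unique solution $G=\mathcal G(F)\in H^{s'+1}$, and $\mathcal G$ is
Lipschitz on this ball.

For $y\in\R$ and $0<\dl\le\frac12$, let $F_q(x)=\dl\,\eta(x)A(y+\dl x)$. Since
$\jb{\dl\xi}\ge\dl\jb{\xi}$ and $s<0$, we have
$\|\dl f(\dl\,\cdot)\|_{H^s}\le\dl^\gamma\|f\|_{H^s}$. Thus
\[
\|F_q-F_0\|_{H^s}\les\dl^\gamma,\qquad \|F_0\|_{H^s}\les\dl|\kk|.
\]
Therefore, there is $a_0>0$ such that, for $\jb{\kk}\dl\le a_0$ and smooth
$q\in\B$,
\begin{equation}\label{Y2}
Y(y+\dl x,y;\kk)=\mathcal G(F_q)(x),\qquad |x|\le1.
\end{equation}
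Comparing with $q=0$ and taking $x=\pm1$ gives \eqref{Y1} for $a=a_0$. The
general case follows by multiplying $O(1+a/a_0)$ such matrices. By \eqref{Y1}
and Cauchy's estimates, the transfer matrices of smooth $q\in\B$ are locally
bounded and locally equicontinuous in $(x,y,\kk)$.

If $q_n\in\B$ and $q_n\to q$ in $\D'$, then $F_{q_n}\to F_q$ in $H^{s'}$ by
Rellich's theorem. By \eqref{Y2}, the transfer matrices of $\chi_{1/n}*q$
therefore converge pointwise, and hence locally uniformly. We define $Y$ as their
limit, which is the usual transfer matrix if $q\in L^1_{\loc}$. The listed
properties, \eqref{Y1}, and \eqref{Y2} pass to the limit, and the same argument
now gives (ii).
\end{proof}

In particular, $Y$ is locally bounded in $(x,y,\kk)$, uniformly in $q\in\B$, and
\begin{equation}\label{Y3}
|Y(x,y;\kk)-I|\les(\jb{\kk}|x-y|)^\gamma\qquad\text{if }\jb{\kk}|x-y|\le1.
\end{equation}
By a solution of \eqref{ZS} we mean a function $\psi(x)=Y(x,0;\kk)c$ with
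$c\in\C^2$. If $q\in L^1_{\loc}$ and $\psi_1\ne0$, then $m=\psi_2/\psi_1$
satisfies
\begin{equation}\label{Ric}
\dx m=r-2\kk m-qm^2,\qquad \dx\log\psi_1=\kk+qm.
\end{equation}

\subsection{Weyl solutions}

\begin{lemma}\label{LEM:W}
Let $\Gamma$ be a ray not contained in $i\R$. For $\kk\in\Gamma$, put
$h=1/\Re\kk$ and $\eps=C_\Gamma|\kk|^{-\gamma}$, with a suitable constant
$C_\Gamma$. If $|\kk|$ is large enough, depending on $\Gamma$, then
$\eps\le\frac1{20}$ and the following hold for all $q\in\B$, with constants
depending on $\Gamma$.
\begin{itemize}
\item[(i)] For $\eps\le a\le\frac1{10}$ and $x\in\R$, the matrix $Y(x+h,x)$ maps
the cone $\mathcal C_a=\{v\in\C^2:|v_2|\le a|v_1|\}$ into itself.

\item[(ii)] There are nonzero solutions $\psi$ and $\varphi$ of \eqref{ZS},
unique up to scalars, which tend to $0$ as $x/h\to-\infty$ and $x/h\to+\infty$,
respectively. They satisfy $|\psi_2|\le\eps|\psi_1|$ and
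$|\varphi_1|\le\eps|\varphi_2|$ on $\R$, and
\[
|\psi(x)|\les e^{-|x|}|\psi(0)|\ \text{ for }x/h\le0,\qquad
|\varphi(x)|\les e^{-|x|}|\varphi(0)|\ \text{ for }x/h\ge0.
\]

\item[(iii)] Let $\phi$ be any nonzero solution with values in
$\mathcal C_{1/10}$ on an interval. Then a continuous branch of $\log\phi_1$ on
this interval satisfies
\[
|\log\phi_1(x)-\log\phi_1(y)-\kk(x-y)|\les|\kk|^{1-\gamma}\jb{x-y}.
\]

\item[(iv)] Suppose that $\Re\kk>0$ on $\Gamma$ and $q\in L^2_{\loc}$, and let
$m=\psi_2/\psi_1$ with $\psi$ as in \textup{(ii)}. Then $2\kk m\to r$ in
$L^2_{\loc}(\R)$ as $\kk\to\infty$ along $\Gamma$, and
\[
\|\kk m\|_{L^2(y-1,y+1)}\les1+\|q\|_{L^2(y-2,y+2)},\qquad y\in\R.
\]
\end{itemize}
\end{lemma}

We call $\psi$ and $\varphi$ the first and second \emph{Weyl solutions}.

\begin{proof}
By \eqref{Y1}, we can choose $C_\Gamma$ so that
$|Y(x\pm h,x)-e^{\pm\kk h\sigma_3}|\le\eps$. Note that $|e^{\kk h}|=e$. For
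$v\in\mathcal C_a$ and $v'=Y(x+h,x)v$, we get
\begin{equation}\label{cone}
|v'_1|\ge(e-\eps-\eps a)|v_1|\ge2|v_1|,\qquad
|v'_2|\le(e^{-1}a+\eps+\eps a)|v_1|\le2a|v_1|.
\end{equation}
This proves (i).

Given $x_0$, take the solution which equals $(1,0)$ at $x_0-nh$, normalize it to
have length one at $x_0$, and let $n\to\infty$ along a subsequence. The limit
$\psi$ lies in $\mathcal C_\eps$ at all points of $x_0+h\Z$. By \eqref{cone} and
\eqref{Y1}, it tends to $0$ as $x/h\to-\infty$. Two solutions with this decay
are proportional, because their determinant is constant. Since $x_0$ was
arbitrary, $\psi$ lies in $\mathcal C_\eps$ everywhere. The stated decay rate
follows from \eqref{cone} and \eqref{Y1} once $|h|\le\log2$. Exchanging the two
components and replacing $h$ by $-h$ gives $\varphi$. This proves (ii).

For $|x-y|\le|\kk|^{-1}$, \eqref{Y1} gives
$\phi_1(x)=e^{\kk(x-y)}\phi_1(y)(1+O(|\kk|^{-\gamma}))$. Taking logarithms and
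adding over $O(|\kk|\jb{x-y})$ steps proves (iii).

Finally, for $|x-y|\le1$, \eqref{Ric} gives
\[
2\kk m(x)=2\kk e^{-2\kk(x-y+2)}m(y-2)
+\int_{y-2}^x2\kk e^{-2\kk(x-z)}(r-qm^2)(z)\,dz.
\]
The first term is $O(|\kk|e^{-2\Re\kk})$. For $\kk\in\Gamma$, the kernels
$2\kk e^{-2\kk x}\mathbf 1_{x>0}$ are $L^1$-normalized dilates of one integrable
function with integral $1$. Since $|m|\le\eps\to0$, (iv) follows.
\end{proof}

\subsection{A rigidity lemma}

\begin{lemma}\label{LEM:rigid}
Let $q,\wt q\in L^1_{\loc}(\R)$ have transfer matrices $Y,\wt Y$. Suppose that
$M(x;\kk)\in\SL$ satisfies
\begin{equation}\label{inter}
M(x;\kk)=Y(x,y;\kk)\,M(y;\kk)\,\wt Y(x,y;\kk)^{-1}
\end{equation}
for all $x,y,\kk$. Suppose also that, for each $x$, the function $M(x;\cdot)$ is
entire of exponential type zero, and $|M_{11}|=|M_{22}|$ for $\kk\in i\R$. Then
$M=\diag(z,z^{-1})$ for a constant $z$, and $q=z^2\wt q$.
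\end{lemma}

\begin{proof}
We first show that $M(x;\cdot)$ is constant. By translation, it suffices to
consider $x=0$. Recall that
\begin{equation}\label{RL}
Y(1,0;i\xi)=e^{i\xi\sigma_3}+o(1)\qquad\text{as }\xi\to\pm\infty,
\end{equation}
and likewise for $\wt Y$. Indeed, $G(x)=e^{-i\xi x\sigma_3}Y(x,0;i\xi)$ solves
$G'=Q_\xi G$, where $Q_\xi$ has off-diagonal entries $e^{-2i\xi x}q$ and
$e^{2i\xi x}r$. Thus $G$ is bounded on $[0,1]$ uniformly in $\xi$, while
$\Theta(x)=\int_0^xQ_\xi\to0$ uniformly by the Riemann-Lebesgue lemma. Hence
$G(1)-I=\Theta(1)G(1)-\int_0^1\Theta Q_\xi G\to0$.

Let $N(\kk)$ be the largest modulus of the entries of $M(0;\kk)$ and $M(1;\kk)$.
A function of exponential type zero which is bounded on a line is constant, by
the theorems of Phragm\'en-Lindel\"of and Liouville. So suppose, for a
contradiction, that $N$ is unbounded on $i\R$. Then, for each $n\ge1$, we can
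choose $0<\dl_n\le\frac1n$ so small that
\[
S_n:=\max_{\xi\in\R}N(i\xi)e^{-\dl_n|\xi|}
\ \ge\ n+\sup_{\kk\in\R}N(\kk)e^{-|\kk|/n}.
\]
Let the maximum be attained at $\xi_n$. Then $N(i\xi_n)\ge n$, and so
$|\xi_n|\to\infty$. In each quadrant, the weight
$e^{-|\Re\kk|/n-\dl_n|\Im\kk|}$ is the modulus of a holomorphic function. Its
product with $N$ vanishes at infinity and is at most $S_n$ on both axes. By the
maximum principle, this product is at most $S_n$ on $\C$. Therefore,
\[
N(i\xi_n+\zeta)\le N(i\xi_n)\,e^{2|\zeta|/n},\qquad\zeta\in\C.
\]
By the theorems of Montel and Liouville, along a subsequence we have
\[
N(i\xi_n)^{-1}M(k;i\xi_n+\zeta)\longrightarrow L_k,\qquad k=0,1,
\]
where the matrices $L_0,L_1$ are independent of $\zeta$ and are not both zero.
We may also assume that $e^{i\xi_n}$ converges. Taking $\zeta\in i\R$ in
\eqref{inter} and using \eqref{RL}, we obtain
\[
L_1=e^{i\tau\sigma_3}L_0e^{-i\tau\sigma_3}\qquad\text{for all }\tau\in\R.
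\]
Hence $L_0$ is diagonal and $L_1=L_0$. Its two diagonal entries have the same
modulus, and $\det L_0=\lim N(i\xi_n)^{-2}=0$. Thus $L_0=L_1=0$, a contradiction.

So $M=M(x)$. By \eqref{inter}, $M$ is locally absolutely continuous, and
\[
M'=\kk[\sigma_3,M]+QM-M\wt Q
\]
for every $\kk$. It follows that $M$ is diagonal. Then $M'$ is diagonal and
$QM-M\wt Q$ is off-diagonal, so both vanish.
\end{proof}

\section{The Lax pair for rough solutions}\label{SEC:3}

\subsection{Approximate solutions}\label{SUBSEC:approx}

For the cubic NLS, let $q=u$. For the mKdV, let $q=\nu u$, where $\nu=1$ if
$\mu=1$ and $\nu=i$ if $\mu=-1$; in this case $r=q$ and $Q=q\sigma_1$. In all
cases $qr=\mu|u|^2$. The equations \eqref{NLS} and \eqref{mKdV} are the case
$E=0$ of
\begin{equation}\label{forced}
\dt q=i\dx^2q-2iq^2r+E
\qquad\text{and}\qquad
\dt q=-\dx^3q+2\dx(q^3)+\dx E,
\end{equation}
respectively. We will prove uniqueness in the following class, which contains
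both the distributional solutions and the solutions of \cite{HKV}.

\begin{definition}\label{DEF:adm}
A function $q\in L^2_{\loc}\cap C([0,T];\D')$ is an \emph{admissible solution}
if there are pairs $(q_n,E_n)$ satisfying \eqref{forced}, with values in $\nu\R$
in the case of the mKdV, such that
\begin{itemize}
\item[$\bullet$] $q_n\in W^{1,1}([0,T];C^k(K))$ and $E_n\in L^1([0,T];C^k(K))$
for all $k$ and all compact intervals $K$,
\item[$\bullet$] $q_n(t)\in\B$ and $q_n(t)\to q(t)$ in $\D'$ for every $t$,
\item[$\bullet$] $q_n\to q$ in $L^2_{\loc}$ and $E_n\to0$ in $L^1_{\loc}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{LEM:adm}
If $u$ is a distributional solution with $u(t)\in\B$ for almost every $t$, then
$q$ is admissible.
\end{lemma}

\begin{proof}
By continuity in $\D'$, we have $q(t)\in\B$ for every $t$. Let
$q_n=\chi_{1/n}*q$, with convolution in $x$. Then \eqref{forced} holds with
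$E_n$ a constant multiple of $\chi_{1/n}*(q^2r)-q_n^2r_n$. Since
$q\in L^3_{\loc}$, both terms converge to $q^2r$ in $L^1_{\loc}$. The time
regularity of $q_n$ follows from the equation.
\end{proof}

The second matrix of the Lax pair is
\begin{align*}
B&=i\begin{pmatrix}2\kk^2-qr&2\kk q+q_x\\2\kk r-r_x&-2\kk^2+qr\end{pmatrix}
&&\text{for the cubic NLS},\\
B&=(2q^2-4\kk^2)A-2\kk q_x\sigma_3\sigma_1-q_{xx}\sigma_1
&&\text{for the mKdV}.
\end{align*}
Let $A_n,B_n,Q_n,Y_n$ be associated with $q_n(t)$, and put
$\mathbf E_n=\left(\begin{smallmatrix}0&E_n\\\mu\bar E_n&0\end{smallmatrix}\right)$.
A direct computation with \eqref{forced} gives
\begin{equation}\label{curv}
\dt A_n-\dx B_n+[A_n,B_n]=
\begin{cases}\mathbf E_n&\text{for the cubic NLS},\\
\dx\mathbf E_n&\text{for the mKdV}.\end{cases}
\end{equation}
To remove the right-hand side, we define at each time
\begin{equation}\label{corr}
\E_n(x)=
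\begin{cases}
\displaystyle\int_0^xY_n(x,y)\,\mathbf E_n(y)\,Y_n(y,x)\,dy
&\text{for the cubic NLS},\\[3mm]
\displaystyle\mathbf E_n(x)
+\kk\int_0^xY_n(x,y)\,[\sigma_3,\mathbf E_n(y)]\,Y_n(y,x)\,dy
&\text{for the mKdV}.
\end{cases}
\end{equation}
Then $\dx\E_n-[A_n,\E_n]$ equals the right-hand side of \eqref{curv}. For the
mKdV, this uses that $\mathbf E_n=E_n\sigma_1$ commutes with $Q_n=q_n\sigma_1$.
It is for this reason that no product $q_nE_n$ appears, and that $L^3_{\loc}$
suffices instead of $L^4_{\loc}$. By the local boundedness of $Y_n$,
\begin{equation}\label{small}
\E_n\longrightarrow0\quad\text{in }L^1_{\loc},\text{ locally uniformly in }\kk.
\end{equation}

Define $\Psi_n(t,x;\kk)$ by solving the second equation of
\begin{equation}\label{Laxn}
\dx\Psi_n=A_n\Psi_n,\qquad\dt\Psi_n=(B_n+\E_n)\Psi_n,\qquad\Psi_n(0,0)=I
\end{equation}
at $x=0$, and then the first equation at each time. By \eqref{curv} and
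\eqref{corr}, the matrix $\dt\Psi_n-(B_n+\E_n)\Psi_n$ solves the first equation
for almost every $t$. It vanishes at $x=0$, so \eqref{Laxn} holds for all $x$.
The coefficients are trace free and entire in $\kk$. Hence $\Psi_n$ takes values
in $\SL$ and is entire in $\kk$.

For a $2\times2$ matrix $X$, let
$X^\sharp=\left(\begin{smallmatrix}\bar X_{22}&\mu\bar X_{21}\\
\mu\bar X_{12}&\bar X_{11}\end{smallmatrix}\right)$. This operation preserves
products and norms. We have $A_n(\kk)^\sharp=A_n(-\bar\kk)$,
$B_n(\kk)^\sharp=B_n(-\bar\kk)$, and $\mathbf E_n^\sharp=\mathbf E_n$. Thus
$\Psi_n(\kk)^\sharp=\Psi_n(-\bar\kk)$. For the mKdV, all coefficients in
\eqref{Laxn} are multiples of $\sigma_1$ when $\kk=0$.

\subsection{The fundamental matrix}

Let $\psi=\Psi_nc$ with $c\in\C^2\setminus\{0\}$, and put $f=\psi_1^2$,
$g=\psi_2^2$, and $p=\psi_1\psi_2$. Dropping the index $n$, we have from
\eqref{Laxn} that
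\begin{equation}\label{sqx}
f_x=2\kk f+2qp,\qquad g_x=-2\kk g+2rp,\qquad p_x=rf+qg,
\end{equation}
and $f_t\simeq2B_{11}f+2B_{12}p$, $g_t\simeq2B_{22}g+2B_{21}p$. Here $\simeq$
denotes equality up to $O(|\E_n||\psi|^2)$. Differentiating \eqref{sqx} and
comparing, we obtain
\begin{equation}\label{sqNLS}
f_t\simeq i(f_{xx}-4qrf-2q^2g),\qquad g_t\simeq-i(g_{xx}-4qrg-2r^2f)
\end{equation}
for the cubic NLS, and
\begin{equation}\label{sqKdV}
f_t+f_{xxx}\simeq3(\dx+2\kk)\big[q^2(f+g)\big],\qquad
g_t+g_{xxx}\simeq3(\dx-2\kk)\big[q^2(f+g)\big]
\end{equation}
for the mKdV.

\begin{proposition}\label{PROP:Psi}
Let $q$ be admissible. A subsequence of $\Psi_n$ converges locally uniformly on
$[0,T]\times\R\times\C$ to a continuous function $\Psi$ with values in $\SL$,
which is entire in $\kk$ and has the following properties.
\begin{itemize}
\item[(i)] $\Psi(0,0)=I$ and $\Psi(t,x)=Y_t(x,y)\Psi(t,y)$, where $Y_t$ is the
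transfer matrix of $q(t)$.
\item[(ii)] $\Psi(t,x;-\bar\kk)=\Psi(t,x;\kk)^\sharp$. For the mKdV,
$\Psi(t,x;0)$ commutes with $\sigma_1$.
\item[(iii)] If $J\subset[0,T]$ is the interval with endpoints $t$ and $t'$,
then
\begin{equation}\label{order}
\big|\Psi(t,x;\kk)\Psi(t',x;\kk)^{-1}\big|
\le C\exp\bigg(C\jb{\kk}^3\Big(T+\int_J\int_{x-1}^{x+1}|q|^2\Big)\bigg),
\end{equation}
where $C$ depends only on $s$ and $R$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\kk$ and $x_0$. Let $V=(f,g)$ be as above, with the norm
$\|V\|=|f|+|g|=|\psi|^2$. Let $0<\dl\le a_1/\jb{\kk}$, where $a_1\le1$ is a small
constant. By \eqref{Y3},
\begin{equation}\label{V}
\|V(t,x)-V(t,x_0)\|\le C(\jb{\kk}\dl)^\gamma\|V(t,x_0)\|
\le\tfrac12\|V(t,x_0)\|
\end{equation}
for $|x-x_0|\le\dl$. Hence the average $P(t)=\int\chi_\dl(x-x_0)V(t,x)\,dx$ has
norm comparable to $|\psi(t,x)|^2$ for all such $x$. We integrate \eqref{sqNLS}
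or \eqref{sqKdV} against $\chi_\dl(\cdot-x_0)$ and move all spatial derivatives
onto $\chi_\dl$. Since $|\kk|\le\dl^{-1}$, this yields
\begin{equation}\label{P}
\|P'(t)\|\les\dl^{-3}\lambda_n(t)\|P(t)\|,\qquad
\lambda_n(t):=1+\int_{x_0-1}^{x_0+1}\big(|q_n|^2+|\E_n|\big)\,dx.
\end{equation}
Take $\dl=a_1/\jb{\kk}$ and apply Gronwall's inequality. As $c$ is arbitrary, we
get
\begin{equation}\label{ordern}
\big|\Psi_n(t,x_0)\Psi_n(t',x_0)^{-1}\big|
\le C\exp\Big(C\jb{\kk}^3\int_J\lambda_n\Big).
\end{equation}
By \eqref{small}, the sequence $\Psi_n$ is therefore locally bounded. By
\eqref{Y3} and Cauchy's estimates, it is locally equicontinuous in $(x,\kk)$,
uniformly in $t$.

It remains to check equicontinuity in $t$ for fixed $x_0$, $\kk$, and $c$. The
sequence $\lambda_n$ converges in $L^1(0,T)$. So, for each fixed $\dl$, the
functions $P$ are equicontinuous by \eqref{P}. Letting $\dl\to0$ in \eqref{V}, we
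see that the functions $\psi_k(\cdot,x_0)^2$, $k=1,2$, are equicontinuous. This
passes to their continuous square roots. Indeed, suppose that
$|\psi_k(t)^2-\psi_k(t')^2|\le\epsilon^2$ for all $t$ in an interval containing
$t'$. Then $\psi_k(t)$ lies within $\epsilon$ of $\psi_k(t')$ or of
$-\psi_k(t')$. If these two closed discs are disjoint, $\psi_k$ stays in the
first one by continuity. In either case, $|\psi_k(t)-\psi_k(t')|\le3\epsilon$.

The Arzel\`a-Ascoli theorem now gives $\Psi$. Property (i) follows from
Lemma~\ref{LEM:Y}\,(ii), property (ii) from the end of
Subsection~\ref{SUBSEC:approx}, and property (iii) from \eqref{ordern} and
\eqref{small}.
\end{proof}

\subsection{A flux identity}

From now on, we fix one such $\Psi$ for each admissible solution. Let
$\psi=\Psi c$ with $c\ne0$. Suppose that $\psi$ takes values in
$\mathcal C_{1/10}$ on $[t_0,t_1]\times K$, where $K$ is an interval. Let
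$m=\psi_2/\psi_1$, and choose a continuous branch of $\log\psi_1$. For the cubic
NLS, we define
\[
\ell=\log\psi_1,\qquad j=2qm_x+q^2m^2,\qquad
(\mathcal L,\Omega,\beta)=(i\dx^2,\,2i\kk^2,\,-i).
\]
For the mKdV, with the principal branch of $\log(1-m^2)$, we define
\begin{gather*}
\ell=\log\psi_1+\tfrac12\log(1-m^2),\qquad
j=\frac{6(1+m^2)m_x^2+8\kk^2m^4(3-m^2)}{(1-m^2)^3},\\
(\mathcal L,\Omega,\beta)=(\dx^3,\,-4\kk^3,\,\kk).
\end{gather*}
By \eqref{Ric}, $m_x$ is locally square integrable, so $j$ is locally
integrable.

\begin{lemma}\label{LEM:flux}
For every $\zeta\in C_c^\infty(\R)$ supported in $K$, we have
\begin{equation}\label{flux}
\int\ell\,\zeta\,dx\,\bigg|_{t=t_0}^{t_1}
=\int_{t_0}^{t_1}\!\!\int\Big(\ell\,\mathcal L\zeta+(\Omega+\beta j)\zeta\Big)\,dx\,dt.
\end{equation}
Moreover, almost everywhere on $[t_0,t_1]\times K$,
\begin{equation}\label{coer}
\mu\Re j\ge|q|^2-C|\kk|^2.
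\end{equation}
\end{lemma}

\begin{proof}
We may assume that $K$ is compact. We first work with $\Psi_nc$ for large $n$,
so that $|m|\le\frac12$. We drop the index $n$, and omit terms of size
$O(|\E_n|)$.

\smallskip
\noindent
$\bullet$ {\bf Case 1:} the cubic NLS.
We have $\ell_t=B_{11}+B_{12}m=i(2\kk^2-qr+2\kk qm+q_xm)$. By \eqref{Ric},
$q_xm=\ell_{xx}-qm_x$ and $-qr+2\kk qm=-qm_x-q^2m^2$. Hence
\[
\ell_t=i\ell_{xx}+2i\kk^2-ij.
\]

\noindent
$\bullet$ {\bf Case 2:} the mKdV.
Let $\rho=f-g=e^{2\ell}$ and $w=\frac{f+g}{f-g}=\frac{1+m^2}{1-m^2}$. By
\eqref{sqx} and \eqref{sqKdV}, we have $\ell_x=\kk w$ and
$\rho_t+\rho_{xxx}=12\kk q^2w\rho$. Thus
\[
\ell_t+\ell_{xxx}=6\kk q^2w-6\ell_x\ell_{xx}-4\ell_x^3
=6\kk w(q^2-\kk w_x)-4\kk^3w^3.
\]
Since $q=\frac{m_x+2\kk m}{1-m^2}$, $w_x=\frac{4mm_x}{(1-m^2)^2}$, and
$w^2-1=\frac{4m^2}{(1-m^2)^2}$, we have
\[
q^2-\kk w_x=\frac{m_x^2}{(1-m^2)^2}+\kk^2(w^2-1).
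\]
Therefore,
\[
\ell_t+\ell_{xxx}=-4\kk^3+\frac{6\kk w\,m_x^2}{(1-m^2)^2}+2\kk^3(w-1)^2(w+2)
=-4\kk^3+\kk j.
\]

In both cases, we integrate against $\zeta$ and let $n\to\infty$. With suitable
branches, $\ell_n\to\ell$ and $m_n\to m$ uniformly on $[t_0,t_1]\times K$. By
\eqref{Ric}, $\dx m_n\to\dx m$ in $L^2$, and so $j_n\to j$ in $L^1$. The omitted
terms vanish in the limit by \eqref{small}. This proves \eqref{flux}.

Using \eqref{Ric} once more, we have $j=2qr-4\kk qm-q^2m^2$ in Case 1, and
$j=6wqr+O(|\kk||q|+|\kk|^2)$ in Case 2. Since $\mu qr=|q|^2$,
$|m|\le\frac1{10}$, and $\Re w\ge\frac9{10}$, we obtain \eqref{coer}.
\end{proof}

\section{Unconditional well-posedness}\label{SEC:4}

\subsection{Evolution of the Weyl solutions}

In this subsection, $q$ is an admissible solution. We begin with the bound at
spatial infinity.

\begin{lemma}\label{LEM:growth}
There is a constant $C_q$ such that
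\[
\int_0^T\int_{x-1}^{x+1}|q|^2\,dy\,dt\le C_q\jb{x},\qquad x\in\R.
\]
\end{lemma}

\begin{proof}
Fix a real $\kk>0$ for which Lemma~\ref{LEM:W} applies. Given $\tau\in[0,T]$,
choose $c$ so that $\psi=\Psi c$ is the first Weyl solution at time $\tau$. Then
$\psi(\tau,\cdot)$ takes values in $\mathcal C_{1/20}$. By continuity, there is
a compact interval $J$, which is a neighborhood of $\tau$ in $[0,T]$, such that
$\psi\in\mathcal C_{1/10}$ on $J\times[0,h]$. By Lemma~\ref{LEM:W}\,(i), the
same holds on $J\times[0,\infty)$. By Lemma~\ref{LEM:W}\,(iii), we have
$|\ell(t,x)|\le C\jb{x}$ there, with $C$ independent of $(t,x)$.

For $x\ge2$, apply \eqref{flux} on $J$ with $\zeta=\eta(\cdot-x)$. This gives
$|\int_J\int j\zeta|\le C\jb{x}$. Hence $\int_J\int|q|^2\zeta\le C\jb{x}$ by
\eqref{coer}. Finitely many such intervals $J$ cover $[0,T]$, which proves the
claim for $x\ge2$. For $x\le-2$, use the same argument with $\kk<0$, so that
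$h<0$. For $|x|\le2$, use $q\in L^2_{\loc}$.
\end{proof}

\begin{lemma}\label{LEM:prop}
Let $\kk$ be as in Lemma~\ref{LEM:W}. If $\Psi(t,\cdot)c$ is the first
\textup{(}second\textup{)} Weyl solution of $q(t)$ for $t=0$, then it is so for
all $t\in[0,T]$.
\end{lemma}

\begin{proof}
We consider the solution which decays at $+\infty$; the other end is treated in
the same way. Constants may depend on $\kk$, $T$, and $q$. For each $t$, choose a
unit vector $c(t)$ such that $\Psi(t,\cdot)c(t)$ decays at $+\infty$. Since
$\Psi(\cdot,0)$ is bounded, Lemma~\ref{LEM:W}\,(ii) gives
\[
|\Psi(t,L)c(t)|\les e^{-L},\qquad L\ge1,\ t\in[0,T].
\]
Fix $t$. By Lemma~\ref{LEM:growth}, we can divide $[0,t]$ into $O(L)$ intervals
$[t_k,t_{k+1}]$ such that $\int_{t_k}^{t_{k+1}}\int_{L-1}^{L+1}|q|^2\le1$. By
\eqref{order}, we then also have $|\Psi(t_{k+1},L)c(t_k)|\les e^{-L}$. Since
$\det\Psi=1$,
\[
\big|\det\big(c(t_k),c(t_{k+1})\big)\big|
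=\big|\det\big(\Psi(t_{k+1},L)c(t_k),\,\Psi(t_{k+1},L)c(t_{k+1})\big)\big|
\les e^{-2L}.
\]
On unit vectors, $|\det(\cdot,\cdot)|$ satisfies the triangle inequality, by the
identity $\det(a,c)\,b=\det(a,b)\,c+\det(b,c)\,a$. Thus
$|\det(c(0),c(t))|\les Le^{-2L}$. Letting $L\to\infty$, we see that $c(t)$ is
proportional to $c(0)$.
\end{proof}

We can now describe $\Psi$ for large $\kk$. For fixed $x$, let
\[
F_t=\begin{pmatrix}1&\varphi_1(x)/\varphi_2(x)\\
\psi_2(x)/\psi_1(x)&1\end{pmatrix},
\]
where $\psi,\varphi$ are the Weyl solutions of $q(t)$. This matrix depends only
on $q(t)$, $x$, and $\kk$. It tends to $I$ as $\kk\to\infty$ along a ray not
contained in $i\R$.

\begin{lemma}\label{LEM:asym}
Fix $t$, $x$, and a ray $\Gamma$ in the open right half-plane. For large
$\kk\in\Gamma$, we have
\[
\Psi(t,x;\kk)\Psi(0,x;\kk)^{-1}=F_t\diag(a,b)\,F_0^{-1},
\]
where $\log|a|=t\Re\Omega+o(|\kk|)$ and $\log|b|=-t\Re\Omega+o(|\kk|)$ as
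$\kk\to\infty$ along $\Gamma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{LEM:prop}, the Weyl solutions can be written as $\psi=\Psi c$ and
$\varphi=\Psi c'$, with $c,c'$ independent of time. This gives the factorization
with $a=\psi_1(t,x)/\psi_1(0,x)$ and $b=\varphi_2(t,x)/\varphi_2(0,x)$. Taking
determinants, we get $ab\to1$. So it suffices to estimate $a$.

Apply \eqref{flux} to $\psi$ on $[0,t]$, with $\zeta=\chi(\cdot-x)$. By
Lemma~\ref{LEM:W}\,(iii),
\[
\ell(\tau,y)=\ell(\tau,x)+\kk(y-x)+o(|\kk|),
\]
uniformly for $\tau\in[0,T]$ and $|y-x|\le1$. Since $\chi$ is even and affine
functions integrate to zero against $\mathcal L\zeta$, we obtain
\begin{equation}\label{asym}
\ell(t,x)-\ell(0,x)=t\Omega+\beta\int_0^t\!\int j\zeta\,dy\,d\tau+o(|\kk|).
\end{equation}
On $[0,T]\times[x-1,x+1]$, we have $m\to0$ uniformly. By
Lemma~\ref{LEM:W}\,(iv) and dominated convergence in time, we also have
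$2\kk m\to r$ in $L^2$ on this set. Hence $m_x=r-2\kk m-qm^2$, $\kk m^2$, and
$qm$ all tend to $0$ in $L^2$. It follows that $j\to0$ in $L^1$, for both
equations. Since $|\beta|\le|\kk|$, the right-hand side of \eqref{asym} is
$t\Omega+o(|\kk|)$. The real part of the left-hand side is $\log|a|+o(1)$.
\end{proof}

\subsection{Uniqueness of admissible solutions}

\begin{theorem}\label{THM:adm}
Two admissible solutions $q,\wt q$ of the same equation with $q(0)=\wt q(0)$ are
equal.
\end{theorem}

\begin{proof}
We put a tilde on all objects associated with $\wt q$, and set
\[
M(t,x;\kk)=\Psi(t,x;\kk)\,\wt\Psi(t,x;\kk)^{-1}.
\]
Since the initial data agree, $\Psi(0,x)=\wt\Psi(0,x)$ and $F_0=\wt F_0$.

\smallskip
\noindent
$\bullet$ {\bf Step 1:} $M(t,x;\cdot)$ has exponential type zero.

By Lemma~\ref{LEM:asym}, on each ray in the open right half-plane we have
\[
M=F_t\diag\big(a/\wt a,\,b/\wt b\big)\wt F_t^{-1},
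\qquad\text{and so}\qquad|M|\le e^{o(|\kk|)}.
\]
By Proposition~\ref{PROP:Psi}\,(ii), the same bound holds on each ray in the
open left half-plane. By \eqref{order}, $|M|\les\exp(C\jb{\kk}^3)$ on $\C$, with
$C$ depending on $x$, $T$, and the two solutions. Let
$\vartheta\in\frac\pi4\Z$ and $\epsilon>0$. The sides of the sector
$|\arg\kk-\vartheta|\le\frac\pi8$ are not vertical, so
$M\exp(-\epsilon e^{-i\vartheta}\kk)$ is bounded on them. The opening of the
sector is less than $\frac\pi3$. By the Phragm\'en-Lindel\"of theorem, this
function is bounded in the sector. The eight sectors cover $\C$, and hence
$|M|\le C_\epsilon e^{\epsilon|\kk|}$.

\smallskip
\noindent
$\bullet$ {\bf Step 2:} The solutions agree up to a factor depending on time.

For almost every $t$, both $q(t)$ and $\wt q(t)$ belong to $L^2_{\loc}(\R)$. For
such $t$, Lemma~\ref{LEM:rigid} applies to $M(t,\cdot\,;\cdot)$. Indeed,
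\eqref{inter} follows from Proposition~\ref{PROP:Psi}\,(i), and
Proposition~\ref{PROP:Psi}\,(ii) gives $M_{22}=\overline{M_{11}}$ for
$\kk\in i\R$. Thus
\begin{equation}\label{z}
M(t,x;\kk)=\diag\big(z(t),z(t)^{-1}\big),\qquad q(t)=z(t)^2\,\wt q(t).
\end{equation}
By continuity, \eqref{z} holds for all $t$, with $z$ continuous and $z(0)=1$.

\smallskip
\noindent
$\bullet$ {\bf Step 3:} $z^2\equiv1$.

For the mKdV, $M(t,x;0)$ commutes with $\sigma_1$, and so $z=z^{-1}$.

For the cubic NLS, fix a large real $\kk$. By Lemma~\ref{LEM:prop}, there is a
single vector $c$ such that $\psi=\Psi c$ and $\wt\psi=\wt\Psi c$ are the first
Weyl solutions at all times. Since $\psi=M\wt\psi$, we have
$\psi_1=z\wt\psi_1$ and $m=z^{-2}\wt m$. Together with \eqref{z}, this gives
$j=\wt\jmath$. Choose the branches so that $\ell=\wt\ell$ at $t=0$. Then
$\ell-\wt\ell$ is a continuous logarithm of $z(t)$, and it is independent of $x$.
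Subtracting the two identities \eqref{flux} on $[0,t]$ with $\zeta=\chi$, we
find that $\ell-\wt\ell=0$. Thus $z\equiv1$.
\end{proof}

\subsection{Proofs of the main theorems}\label{SUBSEC:proofs}

\begin{proof}[Proof of Theorem~\ref{THM:ul}]
Lowering $s$, we may assume that $s<0$. Choose $R$ large, and combine
Lemma~\ref{LEM:adm} with Theorem~\ref{THM:adm}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{THM:mKdV} and~\ref{THM:NLS}]
We use the following results from \cite[Theorems 1.1--1.3]{HKV}. For
$s>-\frac12$, the flow on Schwartz space has a unique jointly continuous
extension \eqref{Phi}. For $-\frac12<s<0$, the map $u_0\mapsto\Phi(\cdot,u_0)$
is also continuous from $H^s(\R)$ to $L^2([-1,1];H^{s+\theta}_{\loc}(\R))$, where
$\theta=\frac12$ for the cubic NLS and $\theta=1$ for the mKdV. By the group
property, the same holds on $[0,T]$.

Let $s_0=\min(s,-\frac16)$ and $u=\Phi(\cdot,u_0)$. Let $u_n$ be Schwartz
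solutions, real in the case of the mKdV, whose data converge to $u_0$ in $H^s$.
Then $u_n\to u$ in $C([0,T];H^s)$ and in $L^2([0,T];H^{s_0+\theta}_{\loc})$.
Since $s_0+\theta>0$, the function $q$ associated with $u$ is admissible, at
regularity $s_0$ and with $E_n=0$. By Lemma~\ref{LEM:adm} and
Theorem~\ref{THM:adm}, every distributional solution in $L^\infty([0,T];H^s)$
with data $u_0$ equals $u$.

For existence, the inequality
$\|v\|_{H^{s_0+2\theta/3}}^3\le\|v\|_{H^{s_0}}\|v\|_{H^{s_0+\theta}}^2$ and the
embedding $H^{1/6}\subset L^3$ show that $u_n\to u$ in $L^3_{\loc}$ if
$s_0+\frac{2\theta}3\ge\frac16$. This condition holds for all $s>-\frac12$ in
the case of the mKdV, and for $s\ge-\frac16$ in the case of the cubic NLS. Then
$u$ is a distributional solution.

Finally, if $s\ge\frac16$, every function in $C([0,T];H^s)$ belongs to
$L^3_{\loc}$, so that the uniqueness is unconditional. Continuous dependence is
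part of \eqref{Phi}.
\end{proof}

\begin{remark}
For $u\in C([0,T];H^s(\R))$, it suffices in Theorems~\ref{THM:mKdV}
and~\ref{THM:NLS} that $u$ belong to $L^3$ on compact subsets of the open strip
$(0,T)\times\R$. Indeed, the theorems give $u(t)=\Phi(t-\tau,u(\tau))$ for
$0<\tau<t<T$, and we can let $\tau\to0$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{THM:T}]
(i) For both signs, the flow of the real mKdV on smooth periodic data extends
continuously to $\R\times H^s(\T)$. For $0\le s<\frac12$ this is due to Forlano
\cite{For} (and to Kappeler-Topalov \cite{KT} in the defocusing case), and for
$s\ge\frac12$ see \cite{CKSTT}. If $s\ge\frac16$, limits of smooth solutions in
$C([0,T];H^s(\T))$ are distributional solutions. They are unique by
Theorem~\ref{THM:ul}.

\smallskip
\noindent
(ii) Let $q_n=\chi_{1/n}*q$ and $E_n$ be as in the proof of
Lemma~\ref{LEM:adm}. The identities \eqref{corr} and \eqref{Laxn} do not require
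any Sobolev bound. Put
\[
\Delta_n(t;\kk)=\tr Y_n(1,0)=\tr\big(\Psi_n(t,1)\Psi_n(t,0)^{-1}\big).
\]
Since $B_n$ is periodic, \eqref{Laxn} gives
\[
\dt\Delta_n=\tr\big((\E_n(1)-\E_n(0))\,Y_n(1,0)\big).
\]
Since $E_n$ is periodic, only the integral in \eqref{corr} contributes. For
$\mu=-1$ and $\kk\in i\R$, the matrix $A_n$ is skew-Hermitian, and so $Y_n$ is
unitary. Hence
\[
\|\dt\Delta_n\|_{L^1(0,T)}\les\jb{\kk}\,\|E_n\|_{L^1([0,T]\times\T)}
\longrightarrow0.
\]
Let $S$ be the set of times at which $q(t)\in L^2(\T)$; it has full measure. For
$t\in S$, we have $\Delta_n(t;\kk)\to\Delta(t;\kk):=\tr Y_t(1,0;\kk)$. Therefore
$\Delta(t;\kk)$ is independent of $t\in S$, first for $\kk\in i\R$ and then, by
analyticity, for all $\kk$.

Fix $t\in S$, and apply Lemma~\ref{LEM:W} to $q(t)$ with $\kk>0$ large. By
uniqueness of the first Weyl solution, $\psi(\cdot+1)$ is a multiple of $\psi$.
By \eqref{Ric}, the multiplier is $\exp(\kk+\int_0^1qm)$. Thus
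$\Delta=2\cosh(\kk+\int_0^1qm)$, and Lemma~\ref{LEM:W}\,(iv) yields
\[
\lim_{\kk\to+\infty}2\kk\big(e^{-\kk}\Delta(t;\kk)-1\big)
=\int_0^1qr\,dx=-\|u(t)\|_{L^2(\T)}^2.
\]
So $\|u(t)\|_{L^2(\T)}$ is constant on $S$, and Theorem~\ref{THM:ul} applies.
\end{proof}

\noindent
{\bf Concluding remark:}
The Sobolev bound enters the proof of Theorem~\ref{THM:ul} only through
Lemma~\ref{LEM:Y}, which is a statement about a linear ODE at a fixed time.
Theorem~\ref{THM:T}\,(ii) shows that this bound can be dropped for the focusing
equations on the circle. We do not know whether the same is true in the
defocusing case, where the transfer matrix is not unitary.

\end{document}
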